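\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\mJ}{\mathcal{J}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\Lie}{\mathfrak{L}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Nij}{\mathfrak{Nij}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}
\newtheorem{prp}{Proposition}
\newtheorem{lma}{Lemma}
\newtheorem{qun}{Question}

\title[Nijenhuis energy at constant Hermitian scalar curvature]{The infimum of the Nijenhuis energy at constant Hermitian scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every closed symplectic manifold with rational symplectic class carries compatible almost complex structures whose Hermitian scalar curvature is exactly constant and whose Nijenhuis energy is arbitrarily small. For such classes this answers a question raised by Evans at Donaldson's suggestion, and shows that the constrained infimum detects neither the K\"ahler condition nor K-stability. The structures are obtained by transplanting a constant scalar curvature K\"ahler metric from any polarised manifold with the same volume and total scalar curvature.
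\end{abstract}
\maketitle

\section{Introduction}
This paper concerns a constrained variational problem for almost complex structures. Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$ and let $\mJ$ be its space of compatible almost complex structures. Each $J\in\mJ$ has a metric $g_J=\omega(\cdot,J\cdot)$, a Nijenhuis tensor $N_J$ and a \emph{Nijenhuis energy}
\[\Nij(J)=\int_M|N_J|_{g_J}^2\,\omega^n.\]
It also has a Chern--Ricci form $\gamma_J$, representing $2\pi c_1$, and a \emph{Hermitian scalar curvature} $s_J$, defined by $s_J\omega^n=2n\gamma_J\wedge\omega^{n-1}$. The average of $s_J$ is
\[\sigma=4\pi n\,\frac{c_1\cdot[\omega]^{n-1}}{[\omega]^n},\]
and we put $\mJ_{CHSC}=\{J\in\mJ:s_J=\sigma\}$. This is the zero set of the moment map for the action of Hamiltonian diffeomorphisms on $\mJ$ \cite{DonMoment}. The zeros of $\Nij$ on it are the constant scalar curvature K\"ahler (cscK) metrics.

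The energy goes back to Blair and Ianus \cite{BI}. L\^e and Wang \cite{LW} asked whether its infimum over $\mJ$ can be positive, and Evans \cite{Ev} showed by neck-stretching that it cannot when $[\omega]$ is rational. He proposed two ways of recovering an invariant. One was to use the $L^{2n}$-norm of $N_J$. The other, which he credits to Donaldson, leads to:
\begin{qun}
Can the infimum of $\Nij$ over $\mJ_{CHSC}$ be positive?
\end{qun}
There are good reasons to expect that it can. The sequence in \cite{Ev} makes no attempt to control $s_J$. Many K\"ahler manifolds have no cscK metric, and the Futaki obstruction persists for almost K\"ahler metrics with symmetry \cite{Lej,KL}. The published constructions of non-integrable elements of $\mJ_{CHSC}$ that we know use symmetry or perturbation of a K\"ahler model, see \cite{AD,Lej,Ver}. Nevertheless we prove:
\begin{thm}\label{main}
If $[\omega]\in H^2(M;\QQ)$ then for every $\epsilon>0$ there is a smooth $J\in\mJ$ with $s_J=\sigma$ and $\Nij(J)<\epsilon$. The same conclusion holds for a $C^\infty$-residual set of symplectic forms on $M$.
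\end{thm}
This follows from a more precise statement, according to which a cscK metric can be moved from one manifold to another as soon as two numbers agree.
\begin{thm}\label{transplant}
Suppose that $[\omega]$ is rational. Let $(X,J_X)$ be a closed connected cscK manifold with rational K\"ahler class and with the same dimension, volume and $\sigma$ as $M$. There is a compact set $Z\subset X$, which is a finite union of submanifolds of codimension at least two, and a symplectic embedding $\iota:X\setminus Z\to M$ with the following property. For every compact $K\subset X\setminus Z$ and every $\epsilon>0$ there is a $J\in\mJ_{CHSC}$ with $\iota^*J=J_X$ on $K$ and $\Nij(J)<\epsilon$.
\end{thm}
For example, the monotone one-point blow-up of $\CC\mathbb{P}^2$ has no compatible cscK metric. Yet it has metrics of constant Hermitian scalar curvature and arbitrarily small energy which, off a set of arbitrarily small volume, are isometric to a product of round spheres. Similarly, a rational symplectic manifold with $c_1\cdot[\omega]^{n-1}=0$ has such metrics which are flat off a set of small volume.

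Combining the two proposals of \cite{Ev} does give a nonzero invariant. This is a short consequence of an estimate of LeBrun, applied to symplectic forms of the kind used by Dr\u{a}ghici \cite{Dr}.
\begin{thm}\label{four}
There are rational symplectic forms on the quintic surface for which $\int|N_J|^4\omega^2$ has a positive infimum over $\mJ_{CHSC}$.
\end{thm}
We do not decide what happens for exponents between $2$ and $4$, or whether Theorem \ref{main} holds for every irrational class.

The proof uses several known ideas. The embedding $\iota$ comes from iterating Biran's decomposition \cite{Bir,Op}; related identifications between complements of skeleta in dimension four appear in \cite{OS}. We insert the topology of $M$ by neck-stretching, as in \cite{Ev}. To solve the equation $s_J=\sigma$ we use Bogovski\u{\i} operators and cancel the cokernel by quadratic terms, a strategy taken from the gluing theory of the Einstein constraint equations \cite{CR,MOT}. The main new step removes the topology of $X$: we show that a Weinstein skeleton can be shrunk to a point at arbitrarily small cost, even when it has codimension two.

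\section{Proof}
We first relax the equation to $s_J=\sigma+\dv V$ and estimate the energy needed to remove $V$. We then construct relaxed solutions by induction on dimension.

\subsection{Pairs}
Two compatible structures are related by $J'=Je^A$ for a unique $g_J$-symmetric $A$ anticommuting with $J$. Put $J_t=Je^{tA}$. Mohsen's formula \cite[Section 3.1]{Lej} reads
\[\tfrac{d}{dt}s_{J_t}=-\dv(J_t\dv_t\dot J_t),\]
where $\dv_t$ is taken with respect to $g_{J_t}$. Hence
\begin{equation}\label{flux}
s_{Je^A}=s_J+\dv\mV(J,A),\qquad \mV(J,A)=-\int_0^1J_t\dv_t(J_tA)\,dt.
\end{equation}
In local coordinates
\begin{equation}\label{fluxloc}
\mV(J,A)^c=g_J^{ab}\partial_aA^c_b+A*(1,\partial J,\partial A),
\end{equation}
where $*$ is bilinear, with coefficients depending smoothly on the point, $J$ and $A$.

A \emph{pair} is a compatible $J$ together with a vector field $V$, its \emph{flux}, such that $s_J=\sigma+\dv V$. On a closed connected manifold every $J$ belongs to a pair. If $P=(J,V)$ and $Q=(Je^A,V')$ are pairs then the $(2n-1)$-form
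\[\nu=(V'-V-\mV(J,A))\lrcorner\,\omega^n\]
is closed. If $\nu=d\beta$ and $\chi$ is a cutoff function, then
\begin{equation}\label{interp}
\bigl(Je^{\chi A},\ V+\mV(J,\chi A)+Y\bigr),\qquad Y\lrcorner\,\omega^n=d(\chi\beta),
\end{equation}
is a pair. It equals $P$ on open sets where $\chi=0$ and $Q$ on open sets where $\chi=1$.

\subsection{Solving the equation in a ball}
Let $B(r)\subset\CC^n$ be the closed ball and $J_0$ the standard complex structure.
\begin{lma}\label{local}
For $n\geq2$ there are $a_0,C>0$ with the following property. Let $J$ be a smooth compatible structure on $B(2)$ and let $f$ be a smooth function of integral zero supported in $B(1)$. Suppose that
\[\|J-J_0\|_{C^{2,1/2}}\leq a\leq a_0,\qquad\|f\|_{C^{0,1/2}}\leq a^2.\]
Then there is a smooth compatible $J'$, equal to $J$ outside $B(1)$, with $s_{J'}=s_J+f$ and $\|J'-J\|_{C^{2,1/2}}\leq Ca$.
\end{lma}
\begin{proof}
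Expand $\mS(A)=s_{J_0e^A}=\mS_1(A)+\mS_2(A)+\cdots$ in homogeneous terms. Write $Av=\mu\bar v$ with $\mu$ a complex symmetric matrix. By \eqref{fluxloc},
\[\mS_1(A)=4\,\mathrm{Re}\sum\partial_{z_j}\partial_{z_k}\mu_{jk}.\]
Let $\mF$ be the space of $C^{0,1/2}$ functions of integral zero supported in $B(1)$. Let $\kk$ be the span of the real linear functions and the Hermitian quadratic forms. Integration defines $\mathfrak m:\mF\to\kk^*$, whose kernel we call $\mF_0$. Note that $\mathfrak m\circ\mS_1=0$.

\emph{The linear term.} Fix a bump function $\theta$ of integral one supported in $B(1/2)$. Bogovski\u{\i}'s operators $T_a$ satisfy $u=\sum\partial_aT_au+\theta\int u$. They preserve support in $B(r)$ for $r\geq1$ and are pseudodifferential of order $-1$ \cite[Section 3]{CM}. Applying the identity three times to $u\in\mF$ gives
\[u=\sum\partial_a\partial_b\partial_c\,T_cT_bT_au+u',\]
where $u'$ is a linear combination of first and second derivatives of $\theta$. Every cubic monomial in the $\partial_{z_j},\partial_{\bar z_j}$ has two factors of the same type, so $\partial_a\partial_b\partial_c$ is $\mS_1$ composed with a first order operator. The terms $\mathrm{Re}(c\,\partial_{z_j}\partial_{z_k}\theta)$ are also in the image of $\mS_1$. The map $\mathfrak m$ is injective on the span of the remaining derivatives of $\theta$. We obtain a pseudodifferential operator $G$ of order $-2$, with the same support property, such that $\mS_1Gu=u$ for $u\in\mF_0$.

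\emph{The quadratic term.} Let $Y_h$ be the Hamiltonian field of $h\in\kk$; it preserves $J_0$. Integrating Mohsen's formula by parts gives the moment map identity: $\frac d{dt}\int hs_{J_t}$ is a nonzero constant times $\int\mathrm{tr}(J_t\dot J_tL_{Y_h}J_t)$. Therefore
\[\int h\,\mS_2(A)=c_n\int\mathrm{tr}(AJ_0L_{Y_h}A),\qquad c_n\neq0.\]
Let $\zeta$ be a nonzero real linear function. As $n\geq2$, there is a constant skew matrix $b$ such that the operators $D_j=\sum b_{jk}\partial_{z_k}$ do not all annihilate $\zeta$. Take $\mu_{jk}=D_jD_k(\chi e^{i\lambda\zeta})$ with $\chi$ a bump function. Then $\mS_1(A)=0$, because $\sum\partial_{z_j}D_j=0$. As $\lambda\to\infty$,
\[\int h\,\mS_2(A)=c\lambda^5\int\chi^2\zeta(Y_h)+O(\lambda^4),\]
with $c\neq0$ of a sign independent of the choices. The functionals $h\mapsto\zeta(Y_h(y))$, for $|y|<1$, span $\kk^*$ and are closed under negation. So finitely many of them, at distinct points $y$, contain zero in the interior of their convex hull. We conclude that there are smooth $A_1,\ldots,A_l\in\ker\mS_1$, with disjoint supports in $B(1)$, such that zero is interior to the convex hull of the vectors $\mathfrak m\mS_2(A_i)$.

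\emph{The equation.} For $t\in\RR^l$, $u\in\mF_0$ and $B\in C^{2,1/2}$ consider
\[F(\tau,B,t,u)=\tau^{-2}\Bigl(\mS\bigl(\tau B+\tau\textstyle\sum t_iA_i+\tau^2Gu\bigr)-\mS(\tau B)\Bigr).\]
This lies in $\mF$ by \eqref{flux}. It extends smoothly to $\tau=0$, and
\[F(0,0,t,u)=u+\sum t_i^2\mS_2(A_i).\]
The last expression has a zero with all $t_i>0$, and its derivative there is onto $\mF$ with finite-dimensional kernel. By the implicit function theorem, $F=f'$ has a solution $(t,u)$ near this zero whenever $\tau,B,f'$ are small. Take $\tau=a/\eta$, $J=J_0e^{\tau B}$ and $f'=f/\tau^2$, choosing first $\eta$ and then $a_0$ small. This gives $J'$ and the estimate.

Finally, $\mS$ is quasilinear, so the equation has the form $u+b\cdot\partial^2Gu=v$. Here $b$ is $O(\tau)$ in $C^{0,1/2}$, and $b,v$ have at least one more derivative than $u$. The operator $\partial^2G$ has order zero, as do its commutators with derivatives and, uniformly, with difference quotients. Taking difference quotients and absorbing the small term shows inductively that $u$ is smooth.
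\end{proof}

\subsection{Removing the flux}
A \emph{cell} for $(J,V)$, of \emph{radius} $r$ and \emph{amplitude} $a\in(0,\frac1{10})$, is a symplectically embedded copy of $B(2r)$ on which
\[r^j|\partial^j(J-J_0)|\leq a\quad(0\leq j\leq3),\qquad r^{j+1}|\partial^jV|\leq a^2\quad(0\leq j\leq2).\]
Its \emph{core} is the interior of $B(r)$ and its \emph{weight} is $a^2r^{2n-2}$. We say that cells \emph{cover} a set if their cores do.
\begin{lma}\label{solve}
Let $(J,V)$ be a pair on $M$, with $n\geq2$. Suppose that finitely many cells of total weight $\epsilon$ cover $\supp V\cup\supp N_J$. Then some $J'\in\mJ_{CHSC}$ equals $J$ outside the cells and has $\Nij(J')\leq C_n\epsilon$.
\end{lma}
\begin{proof}
Denote the cells by $(\psi_i,r_i,a_i)$. Let $e$ be the sum of their indicator functions with coefficients $a_i^2/r_i^2$. Then $\int e\leq C\epsilon$ and $|N_J|^2\leq Ce$. For a small $\eta=\eta(n)$ put
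\[r(y)=\eta\max_i\bigl(\tfrac32r_i-|\psi_i^{-1}y|\bigr)_+,\]
where the $i$th term is zero outside the $i$th cell. This function is $2\eta$-Lipschitz for $g_J$. It is at least $\eta r_i/2$ on the $i$th core, so
\begin{equation}\label{Vbound}|V|\leq C\eta^{-1}re\quad\text{everywhere.}\end{equation}
Choose finitely many $y_m\in\supp V$, with $\rho_m=r(y_m)$, so that the metric balls about them of radii $\rho_m/10$ are disjoint and those of radii $\rho_m/2$ cover $\supp V$. Each ball of radius $3\rho_m$ meets a bounded number of the others, all of comparable size.

Let $i$ attain the maximum at $y_m$. The ball of radius $3\rho_m$ lies in the $i$th cell and $\rho_m\leq2\eta r_i$. Put
\[b_m^2=(a_i\rho_m/r_i)^2+\rho_m|V(y_m)|\leq C\eta.\]
On this ball $|V|$ varies by at most $C\rho_ma_i^2/r_i^2$. Averaging \eqref{Vbound} over the disjoint balls therefore gives $\sum b_m^2\rho_m^{2n-2}\leq C\eta^{-1}\epsilon$.

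Centre the $i$th chart at $y_m$, make a linear symplectic change so that $J=J_0$ there, and rescale by $\rho_m$. On $B(2)$ we then have $\|J-J_0\|_{C^3}\leq Cb_m$ and $\|V\|_{C^2}\leq Cb_m^2$. Transition maps between these charts are bounded in $C^4$, since they are isometries between metrics bounded in $C^3$. Choose functions $\chi_m$, supported in the unit balls and bounded in $C^2$, whose sum is one on $\supp V$.

Sort the balls of radius $3\rho_m$ into a bounded number of families of disjoint balls. Treat the families in turn, applying Lemma \ref{local} in each chart with $f=-\dv(\chi_mV)$. We may take $a$ to be a constant times the sum of $b_m$ and the sizes of the corrections already made in neighbouring charts. There are boundedly many rounds, so these numbers are $O(\sqrt\eta)$ and the lemma applies. Their squares, weighted by $\rho_m^{2n-2}$, sum to at most $C\eta^{-1}\epsilon$. The final structure has $s_{J'}=s_J-\dv V=\sigma$ and satisfies the energy bound.
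\end{proof}

\subsection{Thin sets}
From now until Section \ref{end} we only use cells with $r\leq a^2$. The \emph{cost} $\mC_P(A)$ of a set $A$ is the infimum of the total weight of countably many such cells for $P$ which cover $A$.

Let $X$ be a closed symplectic manifold with a fixed background metric. Given compact sets $Z_0\subset Z$, let $\ell$ and $\ell_0$ be the distances to $Z$ and $Z_0$, truncated at $1$. We call $Z$ \emph{thin} if, for some choice of $Z_0$,
\begin{itemize}
\item $Z$ is a finite union of submanifolds of codimension at least two,
\item $Z\setminus Z_0$ is a coisotropic submanifold of codimension two,
\item $1/\ell\in L^{5/3}$ and $1/\ell_0\in L^{5/2}$.
\end{itemize}
By H\"older's inequality $1/(\ell\ell_0)$ is then integrable. We write $U=X\setminus Z$. Cells in $X$ will always be required to lie in $U$.

For a pair $P=(J,V)$ define, using the background metric,
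\[w_P=\ell^{-1}+\sum_{j=1}^3\ell^{2j-2}|\nabla^jJ|^2+\sum_{j=0}^2\ell^{j-1}|\nabla^jV|.\]
Fix $0<\eta<\frac1{10}$. For $A\subset U$ let $B_y$ be the ball of radius $\eta\ell(y)$ about $y\in A$, and let $A^*=\bigcup B_y$. Say that a function $w$ \emph{bounds} $P$ on $A$ if $\sup_{B_y}w_P\leq\inf_{B_y}w$ for all $y\in A$, and $|J|+\ell^2w_P\leq C_0$ on $A^*$ for some constant $C_0$. In every application $C_0$ will be uniform in the parameters. A pair which is smooth near the closure of $A^*$ in $X$ is bounded by $C/\ell$.
\begin{lma}\label{whitney}
If $w$ bounds $P$ on $A$, then $A$ is covered by cells, each lying in some $B_y$, of total weight at most $C\int_{A^*}w$. Here $C$ depends only on $X$, $\eta$ and $C_0$.
\end{lma}
\begin{proof}
At $y\in A$ take a Darboux chart with uniformly bounded derivatives in which $J(y)=J_0$. Put $r=c\ell(y)$ and $a^2=C_1r\ell(y)\sup_{B_y}w_P$. For $C_1$ large and then $c$ small this is a cell in $B_y$ with $r\leq a^2$. Its weight is at most $C\ell(y)^{2n}\inf_{B_y}w$. Now apply Vitali's covering lemma.
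\end{proof}

Suppose that $U$ is also symplectically embedded in $M$, and that $X$ and $M$ have the same $\sigma$. The \emph{defect} of a pair $P$ defined on $U$ is
\[\delta(P)=\inf_{K_0}\,\sup_K\,\inf_R\ \mC_R(M\setminus K_0).\]
Here $K_0$ and $K$ run over compact subsets of $U$, and $R$ runs over pairs on $M$ which equal $P$ on $K$.

A cell has weight at least $r^{2n-1}$, so cells of small weight have small diameter. Suppose that $\delta(P)=0$ and that $K'\subset U$ is compact. By enlarging $K_0$ and $K$ to contain a fixed neighbourhood of $K'$, we may take all the cells in the definition to be disjoint from $K'$. In particular, having defect zero depends only on the germ of $P$ along $Z$.

\begin{lma}\label{limit}
Let $F\subset Z$ be compact, let $P$ be a pair on $X\setminus F$, and let $\Omega$ be an open neighbourhood of $F$. Suppose that pairs $P_\rho$ on $U$ agree with $P$ outside neighbourhoods which shrink to $F$ as $\rho\to0$. If $\mC_{P_\rho}(\Omega\cap U)\leq\epsilon$ and $\delta(P_\rho)\leq\delta_0$, then $\delta(P)\leq\epsilon+\delta_0$.
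\end{lma}
\begin{proof}
Let $\epsilon'>0$. By Lemma \ref{whitney}, for small $t$ the set $\{0<\ell\leq t\}\setminus\Omega$ is covered by cells for $P$, of total weight less than $\epsilon'$, which stay a fixed distance from $F$. Let $K_0$ be a compact neighbourhood in $U$ of $\{\ell\geq t\}\setminus\Omega$. For small $\rho$, the closure of $U\setminus K_0$ in $U$ is covered by cells for $P_\rho$ of total weight less than $\epsilon+\epsilon'$.

Given $K$, fix such a $\rho$ with $P_\rho=P$ on $K$. Choose a compact $K_1$ which realises $\delta(P_\rho)$ to within $\epsilon'$. Finitely many of our cells cover $K_1\setminus K_0$. Take $R$ equal to $P_\rho$ on $K$ and on these cells, with $\mC_R(M\setminus K_1)<\delta_0+2\epsilon'$. Then $\mC_R(M\setminus K_0)<\epsilon+\delta_0+3\epsilon'$.
\end{proof}

A closed connected symplectic manifold is \emph{prequantised} if it is given a Hermitian line bundle $\Lie$ with a connection of curvature $-2\pi i\omega$. Here is the statement to be proved by induction.
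\begin{prp}\label{induct}
Let $X$ and $M$ be prequantised, with the same dimension, volume and $\sigma$, and suppose that $X$ is K\"ahler. There are a thin set $Z\subset X$ and a symplectic embedding $X\setminus Z\to M$, covered by a connection-preserving isomorphism of line bundles, for which every pair on $X$ has defect zero.
\end{prp}
For $n=1$ take $Z=\emptyset$. The surfaces are symplectomorphic, and their line bundles differ by a flat bundle. This is removed by composing with a symplectic isotopy of suitable flux. In Sections \ref{disc}--\ref{shrink} we assume that $n\geq2$ and that the proposition holds in dimension $2n-2$.

\subsection{A disc bundle over $\Sigma$}\label{disc}
For large $k$, Donaldson's theorem \cite{DonSub} gives a section $\varsigma$ of $\Lie^k\to M$ with $|\bar\partial\varsigma|<|\partial\varsigma|$ along its zero set, which is a connected symplectic hypersurface $\Sigma'$. On $X$ take a holomorphic section of the same power with smooth connected zero set $\Sigma$. Both hypersurfaces are prequantised by $\Lie$ and they have the same volume. By adjunction they have the same average scalar curvature $\sigma_\Sigma$, where
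\begin{equation}\label{adj}
\frac{\sigma_\Sigma}{n-1}=\frac\sigma n-4\pi k.
\end{equation}

Let $\pi:E\to\Sigma$ be the open unit disc bundle of $\Lie^k|_\Sigma$ and put $x(v)=1-|v|^2$. Let $\alpha$ be the multiple of the angular connection form with $d\alpha=\pi^*\omega$. Then $d(x\alpha)$ extends to a symplectic form on $E$. The symplectic neighbourhood theorem identifies neighbourhoods of $\Sigma$ in $E$ and in $X$; we use an isomorphism of normal bundles homotopic to $d\varsigma$.

In the unit frame $\varsigma/|\varsigma|$ the connection is $d-2\pi ik\lambda$, with $d\lambda=\omega$. Trivialising along the fibres by radial parallel transport, we find
\[\lambda-x\alpha=-(2\pi k)^{-1}d\arg(\varsigma/v),\]
and the argument is single-valued. Cutting it off makes $\lambda=x\alpha$ near $\Sigma$. The Liouville field $\xi$ of $\lambda$ is then $x\partial_x$ there. Its backward flow extends the identification to an embedding $E\subset X$, whose complement $\Delta$ is compact and has measure zero. We put $x=0$ on $\Delta$. The same construction gives $E'\subset M$.

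On $X$ we choose $\lambda$ more carefully before extending the embedding. Initially $\xi$ is a positive multiple of the gradient of $-\log|\varsigma|^2$. We may take $d\varsigma$ to be a positive multiple of the identification of normal bundles, so that $\arg(\varsigma/v)$ is $O(|v|)$ with bounded differential. Since $|\xi|\geq c/|v|$, a cutoff close enough to $\Sigma$ leaves $\xi$ gradient-like. A small compactly supported change of the K\"ahler potential makes it Morse, giving a Weinstein structure. Such a structure can be deformed near a critical point, without creating new ones, to any local Weinstein model of the same index \cite[Proposition 12.12]{CE}. Moser's argument restores $\omega$ after these changes. We may thus assume that near each zero
\begin{equation}\label{handle}
\xi=-\tfrac1{10}\,q\partial_q+\tfrac{11}{10}\,p\partial_p+\tfrac12\,z\partial_z,\qquad(q,p,z)\in\RR^l\times\RR^l\times\RR^{2n-2l}.
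\end{equation}
We may also assume that $\xi$ is Morse--Smale. Indeed, adding to $\lambda$ an exact form supported between critical levels changes the holonomy, to first order, by an arbitrary contact vector field, so the usual transversality argument applies.

Now $\Delta$ is the union of the stable manifolds of the zeros, which are isotropic. Order the zeros by index and let $\Delta_i$ be the union of the first $i$ stable manifolds, a compact set. Let $\phi$ be the time $-1$ flow of $\xi$. Each $\Delta_i$ is an attractor for $\phi$: it has arbitrarily small open neighbourhoods $O$ with $\phi(\overline O)\subset O$ and $\bigcap\phi^m(\overline O)=\Delta_i$.

Let $Z^\Sigma\supset Z^\Sigma_0$ be given by the inductive hypothesis for $\Sigma$ and $\Sigma'$. Define
\[Z=\Delta\cup\pi^{-1}(Z^\Sigma).\]
The isomorphism of line bundles over $\Sigma\setminus Z^\Sigma$ gives a symplectic embedding $U\to E'\subset M$. Since $U$ deformation retracts to $\Sigma\setminus Z^\Sigma$ and the curvatures agree, the isomorphism extends over $U$.
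\begin{lma}
$Z$ is thin.
\end{lma}
\begin{proof}
For $n\geq3$ take $Z_0=\Delta\cup\pi^{-1}(Z_0^\Sigma)$. The preimage under $\pi$ of a coisotropic submanifold is coisotropic. For $n=2$ let $Z_0$ be the union of the stable manifolds of dimension at most one. Then $Z\setminus Z_0$ is Lagrangian, and $Z_0$ is a graph of finite length, so $1/\ell_0\in L^{5/2}$.

On $\{x\geq e^{-2}\}$ the remaining integrals are finite by Fubini's theorem. A trajectory in $\{x\leq\frac12\}$ spends a bounded time outside the charts \eqref{handle}, so $|d\phi^{-m}|\leq Ce^{11m/10}$ on $\phi^m\{x\leq\frac12\}$. As $Z$ is invariant,
\[\ell\circ\phi^m\geq ce^{-11m/10}\ell\quad\text{on }\{e^{-2}\leq x\leq e^{-1}\},\]
and likewise for $\ell_0$. The map $\phi^m$ multiplies volume by $e^{-nm}$. The resulting series converge because $\frac53\cdot\frac{11}{10}<2$ and $\frac52\cdot\frac{11}{10}<3$.
\end{proof}

\subsection{Stretching the neck}\label{neck}
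We have $\phi^*\omega=e^{-1}\omega$ and $\dv\xi=n$. Hence
\[\Phi(J,V)=\bigl(\phi_*J,\ e\,\phi_*(V+\sigma\xi/n)-\sigma\xi/n\bigr)\]
takes pairs to pairs. We call $P$ \emph{self-similar} where $\Phi P=P$. The phrase ``near $\Delta_i$'' will refer to a punctured neighbourhood.

The map $\phi^m$ carries a cell for $(J,V+(1-e^{-m})\sigma\xi/n)$ to a cell for $\Phi^m(J,V)$, with the same amplitude and with radius multiplied by $e^{-m/2}$. On $\{x\leq\frac12\}$, adding a bounded multiple of $\xi$ to $V$ changes $w_P$ by a bounded factor. So if $w$ bounds $P$ on $A$ and $A^*\subset\{x\leq\frac12\}$, then
\begin{equation}\label{scale}
\mC_{\Phi^mP}(\phi^mA)\leq Ce^{-m}\int_{A^*}w,
\end{equation}
using cells which each lie in some $\phi^m(B_y)$. In particular, if $P$ is self-similar near $\Delta_i$ and $O$ is a small neighbourhood as above, then
\begin{equation}\label{tail}
\mC_P(\phi^j(O)\cap U)\leq Ce^{-j}\qquad(j\geq1),
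\end{equation}
using cells in $\phi^{j-1}(O)$.

Let $P$ and $Q$ be pairs on $E$, with $P$ self-similar near $\Delta$, and fix a small $t>0$. Since $H^{2n-1}(E)=0$, formula \eqref{interp} gives a pair $R$ equal to $P$ on $\{x\geq e^{-5}t\}$ and to $Q$ on $\{x\leq e^{-6}t\}$. The \emph{neck-stretch} from $P$ to $Q$ is the sequence
\[R_m=\begin{cases}\Phi^mR&\text{on }\{x<e^{-m}t\},\\ P&\text{elsewhere.}\end{cases}\]
If $Q$ extends smoothly over $\Delta$ then so does $R_m$. The same definition applies in $M$.

We next lift pairs from $\Sigma$ by the Calabi ansatz. Fix a positive function $H$ on $(0,1)$ with $H=x$ for $x\leq\frac12$ and $H=4\pi k(1-x)$ near $1$. Given a pair $(J_\Sigma,V_\Sigma)$ with constant $\sigma_\Sigma$, the metric
\[g=x\,\pi^*g_\Sigma+H^{-1}dx^2+H\alpha^2\]
defines a smooth compatible $J$ on $E$. If $\Omega$ is a local unit section of the canonical bundle of $\Sigma$ with $\bar\partial\Omega=b\wedge\Omega$, then $(H^{-1}dx+i\alpha)\wedge\Omega$ satisfies the same equation. Its squared norm is a constant times $(x^{n-1}H)^{-1}$. Therefore $\gamma_J=\pi^*\gamma_{J_\Sigma}-\frac12dd^c\log(x^{n-1}H)$ and
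\[s_J=x^{-1}s_{J_\Sigma}-x^{1-n}(x^{n-1}H)''.\]
Writing $V_\Sigma^h$ for the horizontal lift, put
\[V=x^{-1}V_\Sigma^h+\Bigl(\frac{\sigma_\Sigma}{n-1}-\frac{\sigma x}n-x^{1-n}(x^{n-1}H)'\Bigr)\partial_x.\]
Then $s_J=\sigma+\dv V$. The bracket vanishes at $x=1$ by \eqref{adj}, so $V$ is smooth along $\Sigma$. We call $(J,V)$ the \emph{standard pair} over $(J_\Sigma,V_\Sigma)$. By inspection it is self-similar on $\phi\{x<\frac12\}$.

\begin{lma}\label{standard}
A standard pair on $E$ has defect zero.
\end{lma}
\begin{proof}
Consider a cell of radius $r$ and amplitude $a$ in the base. Over it the disc bundle has a standard form, in which $J$ is a fixed smooth function of the point and of $J_\Sigma$, and $V$ is affine in $V_\Sigma$. Because $r\leq a^2$, the part of $\{x\geq e^{-2}\}$ over the core is covered by $Cr^{-2}$ cells of radius $cr$ and amplitude $a$. Their total weight is at most $C$ times the weight $a^2r^{2n-4}$ of the base cell. On $\{e^{-2}\leq x\leq e^{-1}\}$ we may add a bounded multiple of $\xi$ to $V$ and apply powers of $\phi$. Thus the standard pair $Q'$ on $E'$ over any pair $R'$ on $\Sigma'$ satisfies
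\[\mC_{Q'}(\pi^{-1}A\cap\{x\leq e^{-j}\})\leq Ce^{-j}\,\mC_{R'}(A)\qquad(j\geq0).\]
The constant is independent of $R'$, and $\log x$ varies by less than one on each cell used.

Let $Q$ be standard over $P_\Sigma$ and let $\epsilon>0$. By induction there is a compact $K_0^\Sigma\subset\Sigma\setminus Z^\Sigma$, and there are pairs $R'$ on $\Sigma'$, equal to $P_\Sigma$ on arbitrarily large compact sets, with $\mC_{R'}(\Sigma'\setminus K_0^\Sigma)<\epsilon$. Fix finitely many cells for $P_\Sigma$ covering $K_0^\Sigma$. If $R'=P_\Sigma$ on them, then $\mC_{R'}(\Sigma')$ is bounded independently of $R'$. So for a fixed large $j$ and $K_0=\pi^{-1}(K_0^\Sigma)\cap\{x\geq e^{-j}\}$ we have $\mC_{Q'}(E'\setminus K_0)\leq C\epsilon$.

Given a compact $K\subset U$, choose $R'$ so that $Q'=Q$ on $K$. Let $R_m$ be the neck-stretch from $Q'$ to an arbitrary pair on $M$. The set $\{x\leq e^{-m-2}t\}\subset M$ is covered by the images under $\phi^m$ of finitely many fixed cells, so its cost is $O(e^{-m})$. The cells for $Q'$ which meet its complement are also cells for $R_m$. For large $m$ we therefore have $R_m=Q$ on $K$ and $\mC_{R_m}(M\setminus K_0)\leq(C+1)\epsilon$.
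\end{proof}

\subsection{Changing a pair near $Z$}
\begin{lma}\label{switch}
Let $F$ be compact, with $\Delta_i\subset F\subset Z$ and $F\setminus Z_0$ open in $Z$. Let $P$ be a pair on $X\setminus\Delta_i$ which is self-similar near $\Delta_i$. Let $Q$ be a pair defined off $\Delta_i$ in a neighbourhood of $F$, with $Q=P$ near $\Delta_i$. If every pair on $X\setminus\Delta_i$ which equals $Q$ near $F$ has defect at most $\delta_0$, then $\delta(P)\leq\delta_0$.
\end{lma}
\begin{proof}
We change $P$ to $Q$ first near $F\cap Z_0$ and then near the rest of $F$. Each step produces pairs $P_\rho$ which differ from $P$ only within distance $C\rho$ of $F$ and outside a fixed neighbourhood of $\Delta_i$. Outside any given neighbourhood of $\Delta_i$ they will be bounded by $C/\ell+w_\rho$, with uniform constants, where $\limsup_{\rho\to0}\int w_\rho$ is as small as we please.

This suffices. Take for $\Omega$ the union of $\phi^j(O)$, with $j$ large, and a sufficiently small neighbourhood of $F$. Then \eqref{tail} and Lemma \ref{whitney} make $\mC_{P_\rho}(\Omega\cap U)$ arbitrarily small, and Lemma \ref{limit} applies to each step.

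\emph{Step 1.} The closed form $\nu$ associated with $P$ and $Q$ vanishes near $\Delta_i$. Since $F$ has dimension at most $2n-2$, the \v Cech group $\check H^{2n-1}(F,\Delta_i;\RR)$ is zero. Hence $\nu=d\beta$ near $F$, with $\beta=0$ near $\Delta_i$. Use \eqref{interp}, with $\chi$ the indicator function of the $2\rho$-neighbourhood of $F\cap Z_0$ mollified at scale $\rho$. As $|\nabla^j\chi|\leq C\rho^{-j}$, we can take $w_\rho=C/(\rho\ell)$ on $\{\ell_0\leq C\rho\}$ and zero elsewhere. This is at most $C/(\ell\ell_0)$, so $\int w_\rho\to0$.

\emph{Step 2.} Now $P=(J,V)$ and $Q=(Je^A,V')$ agree near $F$, except along a compact part of the coisotropic submanifold $L=F\setminus Z_0$. Let $p\in\RR^2$ be the fibre coordinate in a tubular neighbourhood of this part, so that $\ell$ is comparable to $|p|$. A single cutoff would cost an amount of order one. We use many small cutoffs, each creating no flux to first order.

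Fix $y\in L$ and a compatible structure on $T_yX$. After raising an index, a tangent vector to the space of compatible structures is the real part of a complex symmetric bilinear form $h$ on $T_y^*X$. Because $L$ is coisotropic, $dp_1$ and $dp_2$ are independent over $\CC$. Let $\Pi$ be the orthogonal complement of their complex span. The form $h$ is freely specified by three blocks:
\begin{itemize}
\item the symmetric matrix $h(dp_a,dp_b)$, which is the cofactor matrix of the Hessian of a unique complex-valued quadratic form $f_2(p)$;
\item the $\Pi^*$-valued vector $h(dp_a,\cdot)|_\Pi$, which is the rotated gradient of a unique $\Pi^*$-valued linear function $f_1(p)$;
\item the restriction $h|_{\Pi\times\Pi}$.
\end{itemize}
Let $\chi$ be a radial function of $p$, equal to one for $|p|\leq\frac34$ and zero for $|p|\geq\frac9{10}$. Define $\mathcal K(p)h$ by multiplying $f_2$, $f_1$ and the third block by $\chi$. Cofactor matrices of Hessians and rotated gradients are divergence-free, so
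\begin{equation}\label{airy}
\sum_a\partial_{p_a}\bigl(\mathcal K(p)h\bigr)(dp_a,\cdot)=0.
\end{equation}
The construction is $O(2)$-equivariant, so it is defined globally along $L$. Apply it to $J_t=Je^{tA}$, for $0\leq t\leq1$. Extend it smoothly to points $y$ near $L$, as an endomorphism $\mathcal K_t(y,p)$ of the space of $g_{J_t}$-symmetric $J_t$-antilinear maps at $y$. We keep it equal to the identity for $|p|\leq\frac34$ and to zero for $|p|\geq\frac9{10}$.

Fix a large integer $T$. Put $\rho_m=2^{-m}\rho$ and $V_t=V+\mV(J,tA)$. On the shell $\rho_{m+1}\leq|p|\leq\rho_m$, for $0\leq m<T$, set $t=m/T$ and
\[\tilde A=T^{-1}\mathcal K_t(y,p/\rho_m)A,\qquad P_\rho=(\tilde J,\tilde V)=\bigl(J_te^{\tilde A},\ V_t+\mV(J_t,\tilde A)\bigr).\]
These pairs fit together, since $V_t+\mV(J_t,A/T)=V_{t+1/T}$, and they extend by $P$ for $|p|\geq\rho$.

We have $|\nabla^j\tilde A|\leq CT^{-1}\rho_m^{-j}$. In the first term of \eqref{fluxloc}, the derivatives falling on $p/\rho_m$ contribute $(T\rho_m)^{-1}$ times a smooth function of $(y,p/\rho_m)$. By \eqref{airy} this function vanishes for $y\in L$, so we gain a factor $\rho_m$. Consequently
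\[|\nabla^j\tilde J|\leq C(1+T^{-1}\ell^{-j}),\qquad|\nabla^j\tilde V|\leq C(\ell^{-j}+T^{-2}\ell^{-j-1}),\]
with $C$ independent of $T$ and $\rho$.

It remains to pass from $(J_1,V_1)$ to $Q=(J_1,V')$. The corresponding form $\nu$ pulls back to zero on $L$ for dimensional reasons. Radial integration in the fibres gives a primitive $\beta$ which vanishes along $L$ and on each fibre where $\nu$ does. Apply \eqref{interp} with $\chi(p/\rho_T)$. The $j$th derivatives of the added flux are $O(\rho_T^{-j})$, so the same estimates hold in this last shell.

We can thus take $w_\rho=CT^{-2}|p|^{-2}$ on $\{c\rho_T\leq|p|\leq C\rho\}$, over a fixed compact part of $L$, and zero elsewhere. Its integral is at most $C/T$.
\end{proof}

\subsection{Shrinking the skeleton}\label{shrink}
The case $i=0$ of the next lemma, where $\Delta_i$ is empty, completes the proof of Proposition \ref{induct}.
\begin{lma}
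A pair $P$ on $X\setminus\Delta_i$ which is self-similar near $\Delta_i$ has defect zero.
\end{lma}
\begin{proof}
We use descending induction on $i$. First suppose that $\Delta_i=\Delta$, and let $R_m$ be the neck-stretch from $P$ to a standard pair $Q$. It equals $Q$ near $\Delta$, so $\delta(R_m)=0$ by Lemma \ref{standard} and Lemma \ref{switch} with $F=Z$. Near each slab $\phi^j\{e^{-2}t\leq x\leq e^{-1}t\}$, the pair $R_m$ is the image under $\Phi^j$ of one of a fixed finite list of smooth pairs. By \eqref{scale}, $\mC_{R_m}(\{x<e^{-j}\}\cap U)\leq Ce^{-j}$ for large $j$, uniformly in $m$. Lemma \ref{limit} gives $\delta(P)=0$.

Now assume the lemma for $\Delta_{i+1}=\Delta_i\cup L$. We first make $P$ self-similar near $\Delta_{i+1}$ at bounded cost, and then use Lemma \ref{switch} to make the cost small.

\emph{Construction.} Choose a small $O$ for $\Delta_i$ as in Section \ref{disc}, with $\Phi P=P$ near $\overline O\setminus\Delta_i$. The flow extends the coordinates \eqref{handle} to a neighbourhood of any compact part of $L$. Writing $u=(p,z)$, we have $L=\{u=0\}$. Choose $b\geq2$ so that $L\cap\{|q|\geq b-1\}\subset O$. For $\rho\leq\rho_1$, with $\rho_1$ small, put
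\[W_\rho=\overline O\cup\{|q|\leq b,\ |u|\leq\rho\}.\]
Since $e^{-1/2}<\frac34$,
\begin{equation}\label{nest}
\phi(W_\rho)\subset O\cup\{|q|<b,\ |u|<\tfrac34\rho\}.
\end{equation}
The set $W_\rho$ contains no zeros outside $\Delta_{i+1}$, so $\bigcap\phi^m(W_\rho)=\Delta_{i+1}$.

Let $P^\rho$ interpolate from $P$ to $\Phi P$ by \eqref{interp}. We use the cutoff $\chi(u/\rho)$, with the same radial profile as before, and the primitive given by radial integration in $u$. Nothing changes on the fibres which meet $\overline O$, because the two pairs agree there. Thus $P^\rho=P$ near $\partial W_\rho$, and $P^\rho=\Phi P$ near $\phi(W_\rho)$. It follows that
\[P_\rho=\begin{cases}P&\text{outside }W_\rho,\\ \Phi^mP^\rho&\text{on }\phi^m(W_\rho)\setminus\phi^{m+1}(W_\rho),\quad m\geq0,\end{cases}\]
is a smooth pair on $X\setminus\Delta_{i+1}$, self-similar on $\phi(W_\rho)$. It differs from $P$ only on the images of the tube $\{|q|\leq b,|u|\leq\rho\}$ under the maps $\phi^m$. These lie in any given neighbourhood of $\Delta_{i+1}$ when $\rho$ is small.

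\emph{Bounded cost.} Put $A=(W_{\rho_1}\setminus\phi^2W_\rho)\cap U$ and $A'=A\cap\phi(W_\rho)$. A point $y\in\phi(W_\rho)$ either lies in a fixed compact subset of $O$ or has $|q|\leq b-1$ and $|u|\leq\frac34\rho$. In both cases $\dist(y,X\setminus W_\rho)\geq c\ell(y)$. We can therefore choose $\eta$, independently of $\rho$, so that $A^*$ misses $\phi^3(W_\rho)$ and $(A')^*\subset W_\rho$.

The set $A^*$ stays a fixed distance from $\Delta_i$, and on it $P_\rho$ is locally one of $P$, $P^\rho$, $\Phi P^\rho$, $\Phi^2P^\rho$. So $P_\rho$ is bounded on $A$ by $C/\ell+w_\rho$, where $w_\rho=C/(\rho\ell)$ within distance $C\rho$ of a fixed compact part of $L$ and is zero elsewhere. The integral of $w_\rho$ is bounded independently of $\rho$. Indeed, if $L\subset Z_0$ then $w_\rho\leq C/(\ell\ell_0)$. Otherwise $L$ has codimension two and $\ell$ is comparable to $|u|$.

For $j\geq0$, the set $\phi^j(W_{\rho_1})\cap U$ is the union of $\phi^j(A)$ and the sets $\phi^m(A')$ with $m>j$. On $\phi^m(W_\rho)$ we have $\Phi^mP_\rho=\Phi^jP_\rho$. By \eqref{scale}, this union is covered by cells for $\Phi^jP_\rho$ of total weight at most $C_1e^{-j}$, where $C_1$ is independent of $j$ and $\rho$.

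\emph{Small cost.} Let $Q$ be any pair on $X\setminus\Delta_i$ which equals $\Phi^jP$ in a neighbourhood $\Omega_1$ of $\Delta_{i+1}$. For small $\rho$, replacing $Q$ by $\Phi^jP_\rho$ in $\Omega_1$ gives a pair $Q_\rho$ which is self-similar near $\Delta_{i+1}$. By induction $\delta(Q_\rho)=0$.

There is a neighbourhood $\Omega\subset\phi^j(W_{\rho_1})$ of $\Delta_{i+1}$, independent of $\rho$, such that each of the above cells which meets $\Omega$ lies in $\Omega_1$. For large $m$ this holds because $\phi^m(W_{\rho_1})\subset\Omega_1$. For the finitely many other $m$ it holds because the distance to $\Delta_{i+1}$ varies by a bounded factor on $\phi^m(B_y)$. Hence $\mC_{Q_\rho}(\Omega\cap U)\leq C_1e^{-j}$, and Lemma \ref{limit} gives $\delta(Q)\leq C_1e^{-j}$.

Finally $\Phi^jP=P$ near $\Delta_i$, so Lemma \ref{switch} with $F=\Delta_{i+1}$ gives $\delta(P)\leq C_1e^{-j}$. Let $j\to\infty$.
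\end{proof}

\subsection{Completion of proof}\label{end}
\begin{proof}[Proof of Theorem \ref{transplant}]
For $n=1$ the two manifolds are symplectomorphic, so let $n\geq2$. Multiplying both forms by the same integer, we may prequantise them. By Proposition \ref{induct} the pair $(J_X,0)$ has defect zero. Given $K$ and $\epsilon$, there are therefore a compact $K_0\subset U$ and a pair $(J,V)$ on $M$, equal to $(J_X,0)$ near $K\cup K_0$, such that $M\setminus K_0$ is covered by cells of total weight less than $\epsilon$ which miss $K$. Finitely many of them cover $\supp V\cup\supp N_J$. Lemma \ref{solve} gives an element of $\mJ_{CHSC}$ which equals $J_X$ on $K$ and has energy at most $C_n\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $n=1$ this is uniformisation. Let $n\geq2$ and let $[\omega]$ be rational, so that $\sigma/4\pi$ is rational. According to the sign of $\sigma$, choose a closed surface of genus $0$, $1$ or $2$ with constant scalar curvature $\sigma$ and rational area. Let $X$ be its product with $n-1$ flat elliptic curves, whose rational areas are chosen so that $X$ and $M$ have the same volume. Theorem \ref{transplant} gives the first assertion.

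For the second, keep $\omega$ rational and take the pair and the finitely many cells from the previous proof. Near the complement of their cores, $J$ is K\"ahler and $V=0$. At each such point there are Darboux coordinates with $J=J_0+O(|z|^2)$. Dropping the restriction $r\leq a^2$, which Lemma \ref{solve} does not need, we cover this complement by $O(r^{-2n})$ cells of radius $r$ and amplitude $Cr^2$. For small $r$, all of $M$ is then covered by finitely many cells of total weight less than $2\epsilon$.

A form $\omega'$ which is $C^\infty$-close to $\omega$ has a pair close to $(J,V)$. By Moser's argument the cells persist, with slightly smaller radii and slightly larger amplitudes. By Lemma \ref{solve}, the constrained infimum is at most $3C_n\epsilon$ for all $\omega'$ near $\omega$. Rational forms are dense, so this bound holds on a dense open set. Intersect these sets over a sequence $\epsilon\to0$.
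\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
Let $\omega_0$ be a K\"ahler form in the class $-c_1$ and let $\Theta$ be a nonzero holomorphic $2$-form. The form $\omega=\omega_0+\mathrm{Re}\,\Theta$ is symplectic and has the same first Chern class. It satisfies $c_1\cdot[\omega]=-c_1^2$ and $[\omega]^2>c_1^2$. Hence
\[(c_1\cdot[\omega])^2<c_1^2\,[\omega]^2,\]
and this persists when $\omega$ is perturbed to be rational.

Every Riemannian metric on a minimal surface of general type satisfies $\|\mathrm{Scal}\|_{L^2}^2\geq32\pi^2c_1^2$ \cite{LeB}. For an almost K\"ahler metric, $s_J=\mathrm{Scal}+c|N_J|^2$ with a universal $c>0$ \cite{AD}. Also $\|\sigma\|_{L^2}^2=32\pi^2(c_1\cdot[\omega])^2/[\omega]^2$. For $J\in\mJ_{CHSC}$ the triangle inequality now gives
\[c\,\|N_J\|_{L^4}^2\geq4\sqrt2\,\pi\Bigl(\sqrt{c_1^2}-\frac{|c_1\cdot[\omega]|}{\sqrt{[\omega]^2}}\Bigr)>0.\qedhere\]
\end{proof}

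\end{document}
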